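\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{myrem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Equidistribution on compactifications of Shimura varieties]{The Equidistribution of Cycles on Compactifications of Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hecke translates of an arbitrary subvariety, and equidistributed sequences of special subvarieties, near the boundary of a non-compact Shimura variety. We prove that no mass escapes to the boundary of any smooth projective compactification, in any dimension and codimension. On a toroidal compactification the normalized cycle classes therefore converge to a tautological class. We then obtain an asymptotic B\'ezout theorem for the whole intersection of these cycles with a fixed quasi-projective subvariety, and we show that its atypical components have negligible total degree. This gives the global form, for Shimura varieties, of the equidistribution theorems of Tayou and Tholozan. It also extends the theorem of M\"oller and Toledo on negative Shimura curves to higher dimensions in the presence of cusps.
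\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over the complex numbers.

A locally symmetric variety $X=\Gamma\backslash D$, such as a moduli space of abelian varieties or of K3 surfaces, carries two natural kinds of sequences of algebraic cycles. They are the Hecke translates of a given subvariety, and the special subvarieties. If $S\subset X$ is the base of a family, their intersections with $S$ are the loci where the fibres acquire an isogeny or extra Hodge classes. Our aim is to determine the asymptotic classes of such cycles $Z_k$ on a compactification of $X$, and the asymptotic size of $Z_k\cap S$.

Inside $X$ the situation is well understood. The normalized volume measures of the $Z_k$ equidistribute, by the work of Clozel--Oh--Ullmo and Eskin--Oh on Hecke points (cf.\ \cite{COU}, \cite{EO}) and of Clozel and Ullmo on special subvarieties (cf.\ \cite{CU}, \cite{Ull}). M\"oller and Toledo passed from measures to currents for Shimura curves on surfaces, cusps included, and deduced that only finitely many of these curves are negative (cf.\ \cite{MT}). Koziarz and Maubon treated compact quotients of higher dimension (cf.\ \cite{KM}), and Zuffetti studied the classes of special subvarieties in the cohomology of open orthogonal Shimura varieties (cf.\ \cite{Zuf}). The work closest to ours is that of Tayou and Tholozan \cite{TT}. They show that the transverse points of $Z_k\cap S$ are distributed according to an invariant differential form $\tau$ on every \emph{relatively compact} open subset of $S$ with negligible boundary.

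This leaves open whether a positive proportion of the intersection runs off to infinity. Equidistribution of measures does not answer the question directly. A K\"ahler metric on a compactification is not dominated by the invariant metric, so a piece of $Z_k$ of small invariant volume could carry much of the class of its closure. In the orthogonal case, global counts for special divisors against curves have been obtained from modular generating series by Tayou, Garc\'ia and Engel--Greer--Tayou (cf.\ \cite{Tay}, \cite{Gar}, \cite{EGT}). That method, surveyed in \cite{GT}, is tied to the cycles of Kudla and Millson. For general Hodge loci there are polynomial upper bounds due to Urbanik (cf.\ \cite{Urb}).

We settle the question for every $X$, in every dimension and codimension. Let $(Z_k)$ be a sequence of Hecke translates, or of totally geodesic subvarieties of a fixed type, which equidistributes in $X$ (Propositions \ref{hecke} and \ref{geodesic}). Then
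\begin{equation}\label{intro-class}
\frac{[\overline{Z}_k]}{\vol(Z_k)}\longrightarrow \tau
\end{equation}
as currents on any smooth projective compactification $\overline{X}$ of $X$, with no boundary term (Theorem \ref{no-escape} in Section 4). If $\overline X$ is toroidal, the class of $\tau$ is a polynomial in the Chern classes of automorphic bundles. For a Siegel variety this identifies the tautological projection of Canning--Molcho--Oprea--Pandharipande \cite{CMOP} with a limit of Hecke averages (Corollary \ref{hecke-class}). For special subvarieties it describes the limits of their classes and restricts their self-intersection numbers (Corollaries \ref{special-class} and \ref{negative}).

Next, let $S\subset X$ be any subvariety of complementary dimension. Counting isolated points branch by branch and with multiplicities, we prove that
\begin{equation}\label{intro-count}
\#(Z_k\cap S)=\vol(Z_k)\Big(\int_S\tau+o(1)\Big),
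\end{equation}
where the count is over the whole of $S$ (Theorem \ref{bezout} in Section 5). No assumption is made on the singularities of $S$, on its position at the boundary, or on the properness of the intersections. For $S$ of arbitrary dimension the same formula holds for the degree of the components of expected dimension, while all other components together have degree $o(\vol(Z_k))$ (Theorem \ref{all-dimensions}).

The proofs do not estimate $Z_k$ near the cusps. Local equidistribution always gives lower bounds. We use a finite projection of the minimal compactification onto projective space to attach to $S$ a residual variety $S'$. B\'ezout's theorem bounds the sum of the intersections with $S$ and with $S'$ from above. The key point is that this upper bound is \emph{exactly} the sum of the two lower bounds (Proposition \ref{exact} in Section 2), so both lower bounds are sharp. The residual construction is the one in Chow's moving lemma (cf.\ \cite[\S11.4]{Ful}); Dinh and Sibony used it for currents in \cite{DS}, to obtain bounds up to a constant factor. The local statements of Section 3 are essentially those of \cite{TT}, and we prove them in the form that we need.

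Our results give no rate of convergence. They use the algebraicity of $X$, and so do not cover non-classical period domains.

\bigskip
\noindent{\bf Notation.}
Let $D=G/K$ be a bounded symmetric domain of dimension $N$, where $G$ is the identity component of its automorphism group. Let $\Gamma\subset G$ be a neat arithmetic lattice, arising from an adjoint $\Q$-group $\mathbf G$. Write $p:D\to X=\Gamma\backslash D$ for the quotient map and $\mu$ for the invariant probability measure on $\Gamma\backslash G$.
\begin{itemize}
\item $X^*$ is the Baily--Borel compactification, and $L$ is the ample $\Q$-line bundle on it which extends $K_X$. The first Chern form of the invariant metric on $K_X$ is a K\"ahler form $\omega$.
\item A form on $X$ is \emph{invariant} if its lift to $D$ is $G$-invariant.
\item Subvarieties are closed, irreducible and algebraic. We put $\vol(Y)=\int_Y\omega^{\dim Y}$ and extend this linearly to cycles. A point has volume one.
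\item $m$ and $c$ are positive integers with $m+c=N$.
\item A real $(c,c)$-form is \emph{positive} if it is nonnegative on every complex $c$-plane. Positivity of currents is meant in the same weak sense.
\end{itemize}

\section{Invariant forms and finite projections of the minimal compactification}

\subsection{Invariant forms as currents}
We recall the consequences of Mumford's theory of good metrics.

\begin{proposition}[Cf.\ \cite{Mum}, \cite{BKK}]\label{mumford}
Let $\overline X$ be a smooth projective toroidal compactification of $X$ with simple normal crossing boundary.
\begin{enumerate}
\item An invariant form $\sigma$ is a polynomial in the Chern forms of automorphic vector bundles. It is integrable on $\overline X$ and defines a closed current. The class $[\sigma]$ of this current is the same polynomial in the Chern classes of the canonical extensions. Thus $\sigma\mapsto[\sigma]$ is a ring homomorphism, and $[\omega]$ is the pull-back of $c_1(L)$.
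\item If $Y\subset X$ is a subvariety and $\sigma$ is invariant of degree $2\dim Y$, then $\int_Y\sigma=[\sigma]\cdot[\overline Y]$. In particular $\vol(Y)$ is the $L$-degree of the closure of $Y$ in $X^*$.
\end{enumerate}
\end{proposition}

Statement (1) rests on Theorems 1.4 and 3.1 and Proposition 3.4 of \cite{Mum}. Statement (2) follows from \cite{BKK}, where the canonical extensions are shown to be log-singular Hermitian bundles; this property persists on a log resolution of $\overline Y$. We call the classes $[\sigma]$ \emph{tautological}. Toroidal compactifications will always be as in the proposition.

\subsection{An exact B\'ezout formula}

\begin{lemma}\label{projection}
Let $\Sigma\subset X$ be a countable set. There are an integer $a>0$, a finite morphism $f:X^*\to\PP^N$ with $f^*\mathcal O(1)=aL$, and a dense Zariski open set $P^\circ\subset\PP^N$, such that $X^\circ:=f^{-1}(P^\circ)$ satisfies $\Sigma\subset X^\circ\subset X$ and $f:X^\circ\to P^\circ$ is \'etale.
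\end{lemma}

\begin{proof}
Embed $X^*$ in $\PP^M$ by a multiple $aL$, with $M>N$. A general linear subspace $\Lambda$ of codimension $N+1$ misses $X^*$, and the projection $f$ from $\Lambda$ is finite. The fibre of $f$ through a given $x\in X$ is $X^*\cap\langle\Lambda,x\rangle$. For general $\Lambda$, the span $\langle\Lambda,x\rangle$ is a general subspace of codimension $N$ through $x$. It misses $X^*\setminus X$, and it meets $X$ transversally by Bertini's theorem. Choose $\Lambda$ so that this holds for every $x\in\Sigma$. Take for $P^\circ$ the complement of the images of $X^*\setminus X$ and of the ramification locus.
\end{proof}

The degree of a closed current on $\PP^N$ is its pairing with the appropriate power of the Fubini--Study form, normalized to represent $c_1(\mathcal O(1))$.

\begin{lemma}\label{inequality}
Let $R$ be a closed positive $(c,c)$-current on $\PP^N$ which is a continuous form on an open set $P^\circ$. For every effective algebraic cycle $A$ of dimension $c$,
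$$\int_{A\cap P^\circ}R\ \le\ \deg R\cdot\deg A .$$
\end{lemma}

\begin{proof}
Average the translates of $R$ against a smooth approximate identity on the unitary group. This gives smooth closed positive forms $R_\epsilon$, cohomologous to $R$, which converge to $R$ locally uniformly on $P^\circ$. We have $\int_AR_\epsilon=\deg R\cdot\deg A$, and Fatou's lemma applies.
\end{proof}

Fix $f$ as in Lemma \ref{projection}. For a form $\sigma$ on $X^\circ$, the form $f_*\sigma$ on $P^\circ$ is the sum of $\sigma$ over the sheets. The next result says that Lemma \ref{inequality} is an equality for the direct images of invariant forms.

\begin{proposition}\label{exact}
Let $S\subset X$ be a subvariety of dimension $c$ which meets $X^\circ$. Every real invariant $(c,c)$-form $\sigma$ satisfies
\begin{equation}\label{exact-formula}
\int_{S\cap X^\circ}f^*f_*\sigma=a^N\vol(S)\int_X\sigma\wedge\omega^m .
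\end{equation}
\end{proposition}

\begin{proof}
Let $A$ be the direct image under $f$ of the closure of $S$. By Proposition \ref{mumford}, $\deg A=a^c\vol(S)$ and $\deg f=a^N\vol(X)$.

First take $\sigma=\omega^c$. The left side of \eqref{exact-formula} is then the volume of the effective cycle $Y$ on $X$ obtained as the closure of $f^*(A|_{P^\circ})$. The closure of $Y$ in $X^*$ has direct image $(\deg f)A$. Proposition \ref{mumford}(2) gives
$$a^c\vol(Y)=\deg f\cdot\deg A=a^{N+c}\vol(X)\vol(S).$$
So \eqref{exact-formula} holds for $\omega^c$.

For any real invariant $\sigma$, homogeneity gives a constant $C$ such that both forms $C\omega^c\pm\sigma$ are positive. In particular both sides of \eqref{exact-formula} converge absolutely. Let $\delta(\sigma)$ be the right side minus the left side. It is linear in $\sigma$, and $\delta(\omega^c)=0$.

Suppose that $\sigma$ is positive. Push the closed current $\sigma$ forward from a toroidal compactification to $\PP^N$. We get a closed positive current $R$ which equals $f_*\sigma$ on $P^\circ$, and Proposition \ref{mumford}(1) gives
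$$\deg R=[\sigma]\cdot(a[\omega])^m=a^m\int_X\sigma\wedge\omega^m.$$
The left side of \eqref{exact-formula} is $\int_{A\cap P^\circ}R$. Hence $\delta(\sigma)\ge0$ by Lemma \ref{inequality}.

For general $\sigma$, we apply this to $C\omega^c\pm\sigma$ and obtain $\pm\delta(\sigma)\ge0$.
\end{proof}

\section{Hecke translates and special subvarieties from the viewpoint of integral geometry}

\subsection{Equidistributed sequences of cycles}
Let $B\subset D$ be a nonempty locally closed complex submanifold of pure dimension $m$ and finite volume. For $g\in G$, write $[gB]$ for the current on $X$ given by $\varphi\mapsto\int_{gB}p^*\varphi$. It depends only on the coset $\Gamma g$.

\begin{definition}\label{equidistributed}
A sequence $(Z_k)$ of nonzero effective algebraic $m$-cycles on $X$ is \textbf{equidistributed with model $B$} if there are probability measures $\mu_k$ on $\Gamma\backslash G$, converging weakly to $\mu$, such that
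\begin{equation}\label{mixture}
\frac{[Z_k]}{\vol(Z_k)}=\frac1{\vol(B)}\int_{\Gamma\backslash G}[gB]\,d\mu_k(g).
\end{equation}
Its \textbf{limit form} is $\tau:=\vol(B)^{-1}\int[gB]\,d\mu(g)$.
\end{definition}

\begin{lemma}\label{interior}
The current $\tau$ is a positive invariant $(c,c)$-form, and
\begin{equation}\label{tau}
\int_X\tau\wedge\sigma=\frac1{\vol(B)}\int_B\sigma
\end{equation}
for every invariant $(m,m)$-form $\sigma$. In particular $\int_X\tau\wedge\omega^m=1$. Moreover $[Z_k]/\vol(Z_k)\to\tau$ as currents on $X$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a continuous $(m,m)$-form on $X$ which is bounded with respect to $\omega$. Since $G$ preserves $\omega$ and $\vol(B)<\infty$, the function $g\mapsto\int_{gB}p^*\varphi$ is bounded and continuous. So $\tau$ is a well-defined positive current, and the convergence follows from $\mu_k\to\mu$. By unfolding, the lift of $\tau$ to $D$ is a multiple of $\int_G[gB]\,dg$, where the integration currents are now taken on $D$. This lift is $G$-invariant, hence smooth. Taking $\varphi=\sigma$ gives \eqref{tau}.
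\end{proof}

The invariant forms make up the cohomology ring of the compact dual of $D$, so \eqref{tau} determines $\tau$ by Poincar\'e duality.

\subsection{The two sources of examples}
For $\alpha\in\mathbf G(\Q)^+$, put $\deg\alpha=\#(\Gamma\backslash\Gamma\alpha\Gamma)$. The Hecke correspondence $T_\alpha$ sends $p(x)$ to $\sum_{\gamma\in\Gamma\backslash\Gamma\alpha\Gamma}p(\gamma x)$. It acts on cycles and multiplies their volume by $\deg\alpha$.

\begin{proposition}\label{hecke}
Assume that $\mathbf G$ is $\Q$-simple and that $\deg\alpha_k\to\infty$. For every subvariety $Z\subset X$ of dimension $m$, the sequence $(T_{\alpha_k}Z)$ is equidistributed. Its limit form satisfies $\vol(Z)\int_X\tau\wedge\sigma=\int_Z\sigma$ for all invariant $(m,m)$-forms $\sigma$.
\end{proposition}

\begin{proof}
Choose disjoint simply connected open subsets of $Z_\reg$ whose union has full measure, and let $B$ be the union of one lift of each to $D$. Then \eqref{mixture} holds for the uniform probability measure $\mu_k$ on $\Gamma\backslash\Gamma\alpha_k\Gamma$. The convergence $\mu_k\to\mu$ is the equidistribution theorem for Hecke points (cf.\ \cite{EO}, and \cite{COU} for congruence groups).
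\end{proof}

Let $D'\subset D$ be a complete totally geodesic complex submanifold of dimension $m$. A subvariety of $X$ is \emph{totally geodesic of type $D'$} if it equals $p(gD')$ for some $g\in G$. Special subvarieties are totally geodesic. Up to translation by $G$ there are finitely many types (cf.\ \cite{Sat}).

\begin{proposition}\label{geodesic}
Let the $Z_k$ be totally geodesic subvarieties of type $D'$ whose normalized volume measures converge to that of $X$. Then $(Z_k)$ is equidistributed, with any ball $B\subset D'$ as a model.
\end{proposition}

\begin{proof}
We may assume that $D'$ contains the point fixed by $K$. Let $G'$ be the stabilizer of $D'$, and let $H$ be the subgroup generated by the transvections along $D'$. Then $H$ is a normal semisimple subgroup of $G'$ without compact factors, and $G'=H(G'\cap K)$.

Write $Z_k=p(g_kD')$. The group $\Gamma_k=g_k^{-1}\Gamma g_k\cap G'$ is a lattice in $G'$, and $\Gamma_k\backslash D'$ is the normalization of $Z_k$. Let $\mu_k$ be the invariant probability measure on $\Gamma\backslash\Gamma g_kG'$. The current $\int_{G'}[hB]\,dh$ on $D'$ is $G'$-invariant, so it is a multiple of $[D']$. Comparing volumes gives \eqref{mixture}.

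The measure $\mu_k$ is the average of the translates under $G'\cap K$ of an $H$-ergodic probability measure $\mu_k'$, which has the same image in $X$. It suffices to show that $\mu_k'\to\mu$. By hypothesis this sequence is tight. By Moore's theorem, $\mu'_k$ is ergodic for a unipotent one-parameter subgroup of $H$. The theorem of Mozes and Shah \cite{MS} says that a probability measure which is a limit of such measures is the invariant measure on a closed orbit of a closed subgroup $M\subset G$.

Any such limit projects to the volume measure of $X$. So $M$ has an open orbit in $D$, and as it acts by isometries it is transitive. Thus $G/M$ is compact. The group $M$ contains a lattice and is therefore unimodular, so $G/M$ has a finite invariant measure. By the Borel density theorem the Lie algebra of $M$ is an ideal, and transitivity forces $M=G$.
\end{proof}

Suppose that $X$ is a connected Shimura variety. A special subvariety is \emph{non-factor} if it is not the image of a fibre $X_1\times\{x\}$ of a special product $X_1\times X_2\to X$ with $\dim X_2>0$. We shall use the following theorem of Ullmo \cite{Ull}, which extends \cite{CU}.

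\smallskip
\noindent$(\ast)$ \emph{Every sequence of non-factor special subvarieties has a subsequence which lies in a special subvariety $Y$ and whose normalized volume measures converge to that of $Y$.}
\smallskip

So Proposition \ref{geodesic} applies to every sequence of non-factor special subvarieties of fixed type which is \emph{strict}, that is, which has only finitely many terms in each proper special subvariety.

\subsection{A lower bound for transverse intersections}
For an effective $m$-cycle $Z$, let $\nu:Z^\nu\to X$ be the disjoint union of the normalizations of its components. A point $z\in Z^\nu$ is a local branch of $Z$. Let $n(z)$ be the multiplicity in $Z$ of its component.

Let $j:Y\to X$ be a holomorphic map from a complex manifold of dimension $c$. Call $(z,y)\in Z^\nu\times Y$ a \emph{transverse pair} if $\nu(z)=j(y)$, the space $Z^\nu$ is smooth at $z$, and $d\nu\oplus dj$ is an isomorphism at $(z,y)$. Let $N(Z,Y)\in[0,\infty]$ be the sum of $n(z)$ over all transverse pairs.

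\begin{lemma}[Cf.\ \cite{TT}]\label{lower}
If $(Z_k)$ is equidistributed with limit form $\tau$, then
$$\liminf_{k\to\infty}\frac{N(Z_k,Y)}{\vol(Z_k)}\ \ge\ \int_Yj^*\tau .$$
\end{lemma}

\begin{proof}
Let $u(g)$ be the number of $(b,y)\in B\times Y$ at which the maps $b\mapsto p(gb)$ and $j$ meet transversally. By the implicit function theorem, $u$ is lower semicontinuous on $\Gamma\backslash G$. Hence $\liminf\int u\,d\mu_k\ge\int u\,d\mu$, and it is enough to prove the following two claims.

\smallskip
\noindent\textbf{Claim 1.} $\int u\,d\mu=\vol(B)\int_Yj^*\tau$.

This is the kinematic formula. By monotone convergence we may assume that $B$ is relatively compact in a larger submanifold. The map $e:(\Gamma\backslash G)\times B\to X$, $e(g,b)=p(gb)$, is a submersion. By definition, $\vol(B)\tau$ is the integral of the volume form $\mu$ along the fibres of $e$. Let $W$ be the fibre product of $e$ and $j$; it is a manifold of dimension $\dim G$. Integrating along the fibres of $W\to Y$ gives $\int_W\mu=\vol(B)\int_Yj^*\tau$. On the other hand, the regular points of $W\to\Gamma\backslash G$ are the transverse intersections. At these points the map preserves orientation, because complex intersections are positive. Thus $\int_W\mu=\int u\,d\mu$.

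\smallskip
\noindent\textbf{Claim 2.} $\int u\,d\mu_k\le\vol(B)\,N(Z_k,Y)/\vol(Z_k)$.

Let $g$ be in the support of $\mu_k$. By \eqref{mixture}, the immersion $b\mapsto p(gb)$ takes values in the support of $Z_k$. It therefore lifts to a local isomorphism $B\to Z_k^\nu$. Let $w_g(z)$ be the number of preimages of $z$, and put $w(z)=\int w_g(z)\,d\mu_k(g)$. Each $w_g$ is lower semicontinuous, and so is $w$ by Fatou's lemma. Formula \eqref{mixture} says that $w(z)=n(z)\vol(B)/\vol(Z_k)$ almost everywhere. Consequently $w(z)\le n(z)\vol(B)/\vol(Z_k)$ at every point. Finally, $\int u\,d\mu_k$ is the sum of $w(z)$ over the countable set of transverse pairs $(z,y)$.
\end{proof}

\section{Limits of cycles on compactifications}

\subsection{No mass on the boundary}
The following theorem applies to every equidistributed sequence, by Lemma \ref{interior}. It needs only the conclusion of that lemma.

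\begin{theorem}\label{no-escape}
Let $(Z_k)$ be a sequence of nonzero effective algebraic $m$-cycles on $X$, and let $\overline X$ be any smooth projective compactification of $X$.

Assume that $[Z_k]/\vol(Z_k)$ converges on $X$ to an invariant form $\tau$ with $\int_X\tau\wedge\omega^m=1$. Then $\tau$ has finite mass on $\overline X$, and the currents $[\overline Z_k]/\vol(Z_k)$ converge on $\overline X$ to the extension of $\tau$ by zero. If $\overline X$ is toroidal, their classes converge in $H^{2c}(\overline X,\R)$ to the tautological class $[\tau]$.
\end{theorem}

\begin{proof}
The assertion is preserved by direct image under a morphism of compactifications. We may therefore assume that $\overline X$ dominates $X^*$. Let $\eta$ be the Fubini--Study form of a projective embedding of $\overline X$. Choose $f$ by Lemma \ref{projection} so that $X^\circ$ meets every component of every $Z_k$. Let $R$ be the direct image of $\eta^m$ under $\overline X\to\PP^N$, and put $d=\deg R$. On $X^\circ$ we have
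$$f^*R=\eta^m+\Theta ,$$
where $\Theta$ is the sum of $\eta^m$ over the other sheets of $f$. The form $\Theta$ is smooth, and it is locally a sum of $m$-th powers of K\"ahler forms. So it pairs nonnegatively with every positive current.

Apply Lemma \ref{inequality} to $R$ and to the direct image of $\overline Z_k$, which has degree $a^m\vol(Z_k)$. We get
\begin{equation}\label{upper-forms}
\int_{Z_k}\eta^m+\int_{Z_k\cap X^\circ}\Theta\ \le\ a^m d\,\vol(Z_k).
\end{equation}

By Crofton's formula, $\eta^m$ is the average of the integration currents on the linear sections $\overline S_t$ of $\overline X$ of codimension $m$. For almost every $t$, the section $S_t=\overline S_t\cap X$ is a subvariety which meets $X^\circ$, and $a^c\vol(S_t)=d$. Proposition \ref{exact} gives $\int_{S_t\cap X^\circ}f^*f_*\tau=a^md$. We average over $t$ and use the identity $\int\eta^m\wedge f^*f_*\tau=\int\tau\wedge f^*f_*\eta^m$ on $X^\circ$. This yields
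\begin{equation}\label{equal-forms}
\int_X\tau\wedge\eta^m+\int_{X^\circ}\tau\wedge\Theta=a^md .
\end{equation}
In particular $\tau$ has finite mass on $\overline X$.

Now test the convergence on $X$ against the forms $\chi\Theta$, where $0\le\chi\le1$ is smooth with compact support in $X^\circ$. Letting $\chi$ increase to $1$, we find
$$\liminf_{k\to\infty}\frac1{\vol(Z_k)}\int_{Z_k\cap X^\circ}\Theta\ \ge\ \int_{X^\circ}\tau\wedge\Theta .$$
Together with \eqref{upper-forms} and \eqref{equal-forms}, this shows that
$$\limsup_{k\to\infty}\frac1{\vol(Z_k)}\int_{\overline Z_k}\eta^m\ \le\ \int_X\tau\wedge\eta^m .$$

The positive currents $[\overline Z_k]/\vol(Z_k)$ thus have bounded mass. Any limit $T$ of a subsequence equals $\tau$ on $X$, and its total mass $\int_{\overline X}T\wedge\eta^m$ does not exceed its mass on $X$. So $T$ puts no mass on $\overline X\setminus X$, and it is the extension of $\tau$ by zero. The last statement follows from Proposition \ref{mumford}(1).
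\end{proof}

\subsection{Consequences for cycle classes}
Fix a toroidal compactification $\overline X$. The intersection pairing is perfect on the tautological classes, since up to a nonzero factor it is Poincar\'e duality on the compact dual. So there is an orthogonal projection $\mathrm{taut}$ from $H^*(\overline X,\R)$ onto the tautological ring. On algebraic classes of a Siegel variety it is the projection considered in \cite{CMOP}.

\begin{corollary}\label{hecke-class}
Assume that $\mathbf G$ is $\Q$-simple. For every subvariety $Z\subset X$ of dimension $m$,
$$\lim_{\deg\alpha\to\infty}\frac{[\overline{T_\alpha Z}]}{\deg\alpha}=\mathrm{taut}\,[\overline Z]\qquad\text{in }H^{2c}(\overline X,\R).$$
\end{corollary}

\begin{proof}
By Proposition \ref{hecke} and Theorem \ref{no-escape}, the limit is $\vol(Z)[\tau]$. By Proposition \ref{mumford}, this class and $[\overline Z]$ have the same pairing with every tautological class.
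\end{proof}

In the next two corollaries, $X$ is a connected Shimura variety.

\begin{corollary}\label{special-class}
Let $(Z_k)$ be any sequence of non-factor special subvarieties of dimension $m$. After passing to a subsequence, the $Z_k$ lie in a special subvariety $Y$, and the currents $[\overline Z_k]/\vol(Z_k)$ converge on $\overline X$ to the direct image of an invariant form on the normalization of $Y$.
\end{corollary}

\begin{proof}
Take $Y$ and the subsequence from $(\ast)$. If $\dim Y=m$, the subsequence is constant. Otherwise let $Y'$ be the normalization of $Y$; it is again a neat arithmetic quotient. Since the measures converge, $Z_k$ is not contained in the singular locus of $Y$ for large $k$. So $Z_k$ is the birational image of a totally geodesic subvariety $Z_k'\subset Y'$. The normalized volume measures of the $Z_k'$ converge to that of $Y'$, and we may assume that their type is fixed. Apply Proposition \ref{geodesic} to $Y'$, and Theorem \ref{no-escape} to a smooth compactification of $Y'$ which maps to $\overline X$. Then take direct images.
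\end{proof}

\begin{corollary}\label{negative}
Let $N=2m$, and assume that some $G$-translate of $D'$ meets $D'$ transversally in a point. Then the non-factor special subvarieties $Z$ of type $D'$ with $\overline Z\cdot\overline Z\le0$ lie in finitely many proper special subvarieties.
\end{corollary}

\begin{proof}
There are countably many special subvarieties. So if the statement fails, these $Z$ include a strict sequence $(Z_k)$. By $(\ast)$, Proposition \ref{geodesic}, Theorem \ref{no-escape} and \eqref{tau},
$$\frac{\overline Z_k\cdot\overline Z_k}{\vol(Z_k)^2}\longrightarrow\int_X\tau\wedge\tau=\frac1{\vol(B)}\int_B\tau .$$
Choose the ball $B$ so large that some translate of $B$ meets $B$ transversally in a point. Then the limit is positive by Claim 1 in the proof of Lemma \ref{lower}. This is a contradiction.
\end{proof}

\begin{myrem}
If $D$ is the ball of dimension $2m$, the transversality assumption holds, and every special subvariety of dimension $m$ is non-factor. Moreover $\tau=\omega^m/\vol(X)$. So along a strict sequence we have $\overline Z_k\cdot\overline Z_k\sim\vol(Z_k)^2/\vol(X)$.
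\end{myrem}

\section{Asymptotic behaviour of intersections with a fixed subvariety}

\subsection{Subvarieties of complementary dimension}
Let $Z$ be an effective $m$-cycle and $S\subset X$ a subvariety of dimension $c$. We count intersections on $Z^\nu$, that is, separately on each branch of $Z$. For an isolated point $z$ of $\nu^{-1}(S)$, let $i(z)\ge1$ be the intersection multiplicity of $S$ with the branch $z$. Define a finite measure on $S$ by
$$I(Z,S)=\sum_{z\text{ isolated in }\nu^{-1}(S)}n(z)\,i(z)\,\delta_{\nu(z)},$$
and write $|I(Z,S)|$ for its total mass. This is the number which appears in \eqref{intro-count}.

Given $f$ as in Lemma \ref{projection}, define the \emph{residual manifold}
$$S'=\{(x,s)\in X^\circ\times S_\reg\ |\ f(x)=f(s),\ x\ne s\},$$
with the map $j:S'\to X$, $j(x,s)=x$. Since $f$ is \'etale on $X^\circ$, this is a complex manifold of dimension $c$.

\begin{lemma}\label{count}
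If $X^\circ$ contains the support of $I(Z,S)$, then
$$|I(Z,S)|+N(Z,S')\ \le\ a^N\vol(S)\vol(Z).$$
\end{lemma}

\begin{proof}
We may assume that $Z$ is a subvariety. For an automorphism $h$ of $\PP^N$, consider the equation
\begin{equation}\label{moved}
f(\nu(z))=h\,f(s),\qquad (z,s)\in Z^\nu\times S.
\end{equation}
The direct images of the closures of $Z$ and $S$ have degrees $a^m\vol(Z)$ and $a^c\vol(S)$. By Kleiman's transversality theorem \cite{Kle} and B\'ezout's theorem, \eqref{moved} has at most $a^N\vol(S)\vol(Z)$ solutions for general $h$. We take such an $h$ close to the identity.

Let $z$ be isolated in $\nu^{-1}(S)$. The map $f$ is biholomorphic near $\nu(z)$. So, near $(z,\nu(z))$, equation \eqref{moved} describes the intersection of the branch $z$ with the general small displacement $f^{-1}hf(S)$ of $S$. By conservation of number it has $i(z)$ solutions there.

A transverse pair $(z,(x,s))$ for $S'$ gives a nondegenerate solution $(z,s)$ of \eqref{moved} for $h=1$, with $s\ne\nu(z)$. This solution persists for $h$ near the identity.

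These points $(z,\nu(z))$ and $(z,s)$ of $Z^\nu\times S$ are all distinct, so any finite set of them has disjoint neighbourhoods. Adding up the solutions in these neighbourhoods proves the inequality.
\end{proof}

\begin{theorem}\label{bezout}
Let $(Z_k)$ be an equidistributed sequence of $m$-cycles with limit form $\tau$, and let $S\subset X$ be any subvariety of dimension $c$. We have:
\begin{enumerate}
\item $\displaystyle\lim_{k\to\infty}\frac{|I(Z_k,S)|}{\vol(Z_k)}=\lim_{k\to\infty}\frac{N(Z_k,S_\reg)}{\vol(Z_k)}=\int_S\tau$.
\item The measures $I(Z_k,S)/\vol(Z_k)$ converge to $\tau|_S$ against all bounded continuous functions.
\item On a toroidal compactification, $\overline Z_k\cdot\overline S=|I(Z_k,S)|+o(\vol(Z_k))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $f$ so that $X^\circ$ contains a point of $S$ and the supports of all the $I(Z_k,S)$. In the sum which defines $f^*f_*\tau$ at a point $s\in S$, separate the sheet through $s$ from the other sheets. Proposition \ref{exact} and Lemma \ref{interior} then give
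$$\int_S\tau+\int_{S'}j^*\tau=a^N\vol(S).$$
By Lemma \ref{count}, and by Lemma \ref{lower} applied to $S'$,
$$\limsup_{k\to\infty}\frac{|I(Z_k,S)|}{\vol(Z_k)}\ \le\ a^N\vol(S)-\int_{S'}j^*\tau=\int_S\tau .$$

For every open set $U\subset X$ we have $I(Z_k,S)(U)\ge N(Z_k,S_\reg\cap U)$, and Lemma \ref{lower} gives
$$\liminf_{k\to\infty}\frac{N(Z_k,S_\reg\cap U)}{\vol(Z_k)}\ \ge\ \int_{S\cap U}\tau .$$
The case $U=X$ proves (1). The lower bound on all open sets and the convergence of the total masses imply (2), by the portmanteau theorem. Finally, (3) follows from (1), Theorem \ref{no-escape} and Proposition \ref{mumford}(2).
\end{proof}

\subsection{Typical and atypical components}
Now let $S\subset X$ have any dimension. Each irreducible component $W$ of $\nu^{-1}(S)\subset Z^\nu$ has dimension at least $\dim S-c$. We call $W$ \emph{typical} if equality holds, and \emph{atypical} otherwise. Put $\vol(W)=\int_W\nu^*\omega^{\dim W}$. Let $n(W)$ be the multiplicity of the component of $Z$ on which $W$ lies. For typical $W$, let $i(W)$ be the multiplicity of $W$ in the pull-back of the cycle $S$ by $\nu$.

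\begin{theorem}\label{all-dimensions}
Let $(Z_k)$ be an equidistributed sequence of $m$-cycles with limit form $\tau$, and let $S\subset X$ be any subvariety. Let $W$ run over the components of $\nu^{-1}(S)\subset Z_k^\nu$. We have:
\begin{enumerate}
\item If $\dim S\ge c$, then
$$\lim_{k\to\infty}\frac1{\vol(Z_k)}\sum_{W\ \mathrm{typical}}n(W)\,i(W)\vol(W)=\int_S\tau\wedge\omega^{\dim S-c}.$$
\item In all cases,
$$\lim_{k\to\infty}\frac1{\vol(Z_k)}\sum_{W\ \mathrm{atypical}}n(W)\vol(W)=0 .$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $aL$ be very ample. For $0\le e\le\dim S$, let $S_e$ be the intersection of $S$ with $e$ very general members of $|aL|$. Only countably many components $W$ occur as $k$ varies, so the following holds for all $k$ at once. By Proposition \ref{mumford}(2), each $W$ of dimension $e$ contributes exactly $a^e\vol(W)$ isolated points to $\nu^{-1}(S_e)$. There are no other isolated points. If $W$ is typical, each of its points has intersection multiplicity $i(W)$.

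To prove (1), take $e=\dim S-c$ and apply Theorem \ref{bezout} to the components of $S_e$. It remains to note that $\int_{S_e}\tau=a^e\int_S\tau\wedge\omega^e$, by Proposition \ref{mumford}.

To prove (2), fix $e>\dim S-c$, so that $\dim S_e<c$. Let $S^+$ be the intersection in $X$ of $m$ very general hypersurfaces of a fixed large degree which contain $S_e$. It has pure dimension $c$. Let $z$ be an isolated point of $\nu^{-1}(S_e)$. The equations of $S_e$ generate an ideal of finite colength in the local ring of $Z_k^\nu$ at $z$. This ring has dimension $m$, so $m$ general linear combinations of the equations form a system of parameters. Thus $z$ is still isolated in $\nu^{-1}(S^+)$. It follows that
$$a^e\sum_{\dim W=e}n(W)\vol(W)\ \le\ \sum_{Y}I(Z_k,Y)(S_e\cap Y),$$
where $Y$ runs over the components of $S^+$. Each $S_e\cap Y$ is a closed set of measure zero for $\tau|_Y$. By Theorem \ref{bezout}(2), the right side is $o(\vol(Z_k))$. Summing over $e$ finishes the proof.
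\end{proof}

\begin{example}
Let $X$ be the Siegel variety of genus five and level $\ell\ge3$, and let $Z\subset X$ be the closure of the Jacobian locus, which has codimension three. Faber computed that $\mathrm{taut}\,[\overline Z]=72\lambda_1\lambda_2-48\lambda_3$, where the $\lambda_i$ are the Chern classes of the Hodge bundle (cf.\ \cite{Fab}). For a prime $q\equiv1\pmod\ell$, let $T_q$ be the correspondence given by quotients by maximal isotropic subgroups of the $q$-torsion. It has degree $\prod_{i=1}^5(q^i+1)$. So for every threefold $S\subset X$, complete or not,
$$|I(T_qZ,S)|=q^{15}\Big((72\lambda_1\lambda_2-48\lambda_3)\cdot\overline S+o(1)\Big)\qquad(q\to\infty).$$
The left side counts the isolated members of $S$ which have such a quotient in $Z$, together with the isogeny.
\end{example}

\end{document}
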